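\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{remark}
\newtheorem{cla}{Claim}
\DeclareMathOperator{\Dim}{Dim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Algorithmic information, random parameters,\\ and projections without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a polynomial map carries the most algorithmic information at a random argument. If $P:\R^k\to\R^m$ has arbitrary real coefficients and the conditional dimension $\dim(b|P)$ is $k$, then $\dim(P(b)|b)\geq\dim(P(a)|a)$ for \emph{every} $a$. The analytic input is the recently proved Kakeya maximal estimate. We give three applications.
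\begin{enumerate}
\item Let a family of maps depend polynomially on a parameter. For every analytic set, almost every parameter gives an image of the largest dimension that any parameter gives. No transversality or curvature is assumed, and we bound the dimension of the exceptional parameters.
\item Extending every piece in a union of full-dimensional pieces of planes, spheres, or other rationally parametrized varieties to the whole variety changes neither the Hausdorff nor the packing dimension of the union.
\item The conjectured exponent $\frac{n-1}{2}+\frac{n+1}{2}s$ for Furstenberg sets in $\R^n$ is correct when the points on each line are evenly spaced. We prove this at a single scale for all $n$ and $s$, and for Hausdorff dimension when $s\leq\frac{2}{n+1}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

This paper is about how the information in the value of a polynomial depends on where the polynomial is evaluated. A matrix of polynomials has its largest rank at a generic point. We show that the same is true with Kolmogorov complexity in place of rank, and we use this to prove new theorems about classical fractal dimensions.

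J.~H. Lutz and N.~Lutz~\cite{LutLut18} introduced the point-to-set principle, which expresses the dimension of a set through the complexities of its individual points. They used it to reprove Davies's theorem on plane Kakeya sets~\cite{Davi71}. Their key lemma bounds from below the complexity of a random point on a line in the plane, and they explained why its proof breaks down in higher dimensions. The Kakeya conjecture has since been settled by other means, in $\R^3$ by Wang and Zahl~\cite{WanZah25} and in all dimensions through OpenAI's proof of the local smoothing conjecture~\cite{OpenAI26,Wang26}. We take the resulting maximal estimate as given and ask what general law lies behind the lemma of~\cite{LutLut18}.

Our answer is Theorem~\ref{thm:main}. For a polynomial map of any degree, in any number of variables, and at every precision, the value at a random argument is at least as complex as the value at any other argument. If the argument is only partly random, the loss is linear in its randomness deficiency.

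The main classical consequence concerns projections. Marstrand's theorem~\cite{Mars54} says that almost every orthogonal projection of an analytic plane set has the largest possible dimension. The usual extensions to other families of maps require transversality~\cite{PerSch00} or curvature~\cite{GaGuWa24}. Without such a hypothesis, it is not clear that the dimension of the image is even constant almost everywhere. F\"assler and Orponen~\cite{FasOrp13} proved this constancy for one special family of projections. We prove it for \emph{every} polynomial family, for both Hausdorff and packing dimension, and we identify the constant as the maximum over all parameters (Theorem~\ref{thm:proj}). Thus one good parameter suffices to prove an almost-everywhere projection theorem. For linear maps, even a good limit of the family suffices (Theorem~\ref{thm:limit}). As an example, we obtain the sharp projection theorem for an arbitrary linear map composed with an irreducible representation of $\mathrm{SL}_2(\R)$.

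The second application concerns Keleti's conjecture~\cite{Kele16} that extending line segments to lines does not increase the Hausdorff dimension of their union. Keleti and M\'ath\'e~\cite{KelMat22} derived it from the Kakeya conjecture. Falconer and Mattila~\cite{FalMat16} treated hyperplanes, and Bushling and Fiedler~\cite{BusFie25} proved the packing dimension version for lines in the plane. Theorem~\ref{thm:ext} covers both dimensions and all rationally parametrized varieties.

The third application concerns sets in $\R^n$ that meet a line in every direction in dimension $s$. Such sets are conjectured to have dimension at least $\frac{n-1}2+\frac{n+1}2s$~\cite{Wolf99,Zhan17}. Ren and Wang~\cite{RenWan23} proved this in the plane, after Fu, Gan, and Ren~\cite{FuGaRe22} had treated evenly spaced points there. Zhang~\cite{Zhan17} proved a discrete model, with exact incidences, in every dimension. Theorem~\ref{thm:furst} gives the conjectured exponent for evenly spaced points in every dimension, with approximate incidences. The maximal estimate alone gives only $ns$.

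Some of the ideas have antecedents. Over finite fields, the counterparts of Theorem~\ref{thm:main} are the curve merger of Dvir and Wigderson~\cite{DviWig11} and the estimates of Ellenberg, Oberlin, and Tao~\cite{ElObTa10}. Our passage from curves to lines is a companion linearization with free coefficients added; for another use of lifting to straighten curves, see Nadjimzadah~\cite{Nadj26}. Our handling of oracles for analytic sets follows N.~Lutz and Stull~\cite{LutStu24}. We do not give a new proof of the Kakeya conjecture, and we do not settle the Furstenberg conjecture for general sets.

Section~\ref{sec:prelim} reviews complexity and dimension. Section~\ref{sec:curves} proves a counting lemma for polynomial curves, and Section~\ref{sec:main} turns it into the main theorem. Sections~\ref{sec:proj}--\ref{sec:furst} give the three applications. Several supporting proofs are in the appendix.

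\section{Complexities of Points and Polynomials}\label{sec:prelim}

Let $K(\cdot|\cdot)$ denote prefix Kolmogorov complexity~\cite{LiVit08}. Logarithms are to base $2$. For $x\in\R^n$ and $r\in\N$, let $x\uh r=2^{-r}\lfloor 2^rx\rfloor$, coordinatewise, and put
\[K_r(x)=K(x\uh r)\,,\qquad K_r(x|y)=K(x\uh r\,|\,y\uh r)\,.\]
A finite string may be added to the condition. These quantities agree with those of~\cite{LutLut18} up to $O(\log r)$~\cite{LutStu20}. The \emph{dimension} $\dim(x)$ and the \emph{conditional dimension} $\dim(x|y)$ are the lower limits of $K_r(x)/r$ and $K_r(x|y)/r$. The upper limits are $\Dim(x)$ and $\Dim(x|y)$. A superscript denotes an oracle.

We use the following standard facts without comment. Each holds up to $O(\log r)$, uniformly in the oracle, for objects described by $O(r)$ bits.
\begin{enumerate}
\item The chain rule: $K(u,v|w)=K(u|w)+K(v|u,w)$.
\item If $g$ is computable and Lipschitz near $x$, then $K_r(g(x)|x)=0$.
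\item If a finite set $S$ can be enumerated from $w$ and $O(\log r)$ further bits, then $K(u|w)\leq\log|S|$ for all $u\in S$. Every nonempty finite set $S$ has a member with $K(u|w)\geq\log|S|$. Here $w$ may have any length.
\item $K_r^y(x)\leq K_r(x|y)$.
\end{enumerate}

\begin{thm}[Point-to-set principles~\cite{LutLut18}]\label{thm:p2s}
For every nonempty $E\subseteq\R^n$,
\[\dim_H(E)=\min_{A\subseteq\N}\,\sup_{x\in E}\dim^A(x)\qquad\text{and}\qquad\dim_P(E)=\min_{A\subseteq\N}\,\sup_{x\in E}\Dim^A(x)\,.\]
\end{thm}

Let $I_r(x)$ be the half-open dyadic cube of side $2^{-r}$ that contains $x$. The next observation is well known, and its proof is recalled in the appendix.

\begin{obs}\label{obs:typ}
Let $\mu$ be a Borel probability measure on $\R^n$.
\begin{enumerate}
\item For every oracle $A$ and $\mu$-almost every $x$, $K^A_r(x)\geq-\log\mu(I_r(x))-O(\log r)$.
\item For some oracle $A$ and $\mu$-almost every $x$, $K^A_r(x)\leq-\log\mu(I_r(x))+O(\log r)$.
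\end{enumerate}
\end{obs}

Call $c\in\R^k$ \emph{generic for} $y$ if $\dim(c|y)=k$. By Observation~\ref{obs:typ}, Lebesgue-almost every $c$ is generic for a given $y$. If $c$ is generic for $(x,z)$, then the chain rule gives
\begin{equation}\label{eq:generic}
K_r(x|z,c)=K_r(x|z)+o(r)\,.
\end{equation}

For positive integers $k,m,d$, let $\cP(k,m,d)$ be the space of polynomial maps $\R^k\to\R^m$ of degree at most $d$. We identify such a map with its vector of coefficients, so that it has a complexity at each precision.

\section{From Lines to Polynomial Curves}\label{sec:curves}

For $f:\R^n\to\R$ and a unit vector $e$, let $f^*_\delta(e)$ be the supremum of the averages of $|f|$ over tubes of length $1$, radius $\delta$, and direction $e$.

\begin{thm}[Kakeya maximal estimate]\label{thm:kakeya}
For all $n\geq2$ and $\ve>0$ there is a constant $C$ such that, for all $0<\delta<1$ and all $f\in L^n(\R^n)$,
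\[\|f^*_\delta\|_{L^n(S^{n-1})}\leq C\delta^{-\ve}\|f\|_{L^n(\R^n)}\,.\]
\end{thm}

This follows from the local smoothing theorem in the manuscript~\cite{OpenAI26} (see also~\cite{Wang26}) by the classical implications of Sogge, Tao, and Bourgain~\cite{Sogg91,Tao99,Bour91}. All of our theorems depend on it, and only through the next lemma.

Let $N_\delta(E)$ be the least number of balls of radius $\delta$ that cover $E$.

\begin{lem}\label{lem:count}
For all $m,d,R\geq1$ and $\ve>0$ there is a constant $c>0$ with the following property. Let $0<\delta<1$ and $0<\lambda\leq1$. Let $\cQ$ be a finite set of polynomials $Q(t)=\sum_{j=0}^dc_jt^j$, with $c_j\in\R^m$ and $|c_j|\leq R$, whose top coefficients $c_d$ are $\delta$-separated. Suppose that for each $Q\in\cQ$ the bounded set $E\subseteq[-R,R]\times\R^m$ contains $(t,Q(t))$ for at least $\lambda/\delta$ values of $t$ that are $\delta$-separated. Then
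\[N_\delta(E)\geq c\,\delta^{\ve-1}\lambda^{dm+1}|\cQ|\,.\]
\end{lem}

The exponent $dm+1$ cannot be lowered. To see this, take $Q(t)=yt^d$ with $y$ in a $\delta$-grid of $[0,1]^m$, and let $0\leq t\leq\lambda=\delta^{1/d}$. For $m=1$, the exponent is the one found for plane curves by Wolff~\cite{Wolf97} and Zahl~\cite{Zahl23}.

The idea is to replace each curve by many lines in a larger space. The set $E$ and the number of directions grow by the same factor, so nothing is lost.

\begin{proof}
The case $d=1$ is the usual discrete form of Theorem~\ref{thm:kakeya} and is checked in the appendix. Let $d\geq2$, and let $Z=(\delta\Z\cap[0,1))^{m(d-1)}$. For $Q\in\cQ$ and $z=(z_1,\ldots,z_{d-1})\in Z$, put $z_0=0$ and $z_d=c_d$. Define an affine map $L=(L_0,\ldots,L_{d-1}):\R\to(\R^m)^d$ by
\[L_j(t)=c_j-z_j+tz_{j+1}\,.\]
The terms involving $z_1,\ldots,z_{d-1}$ telescope, so
\begin{equation}\label{eq:horner}
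\sum_{j=0}^{d-1}t^jL_j(t)=Q(t)\,.
\end{equation}
The slope of $L$ is $(z_1,\ldots,z_{d-1},c_d)$. We therefore have $|Z||\cQ|$ lines with $\delta$-separated slopes.

Let $B$ be a ball in $(\R^m)^{d-1}$, depending only on $m,d,R$, that contains $(L_1(t),\ldots,L_{d-1}(t))$ for all these lines and all $|t|\leq R$. Let $E'$ be the image of $E\times B$ under the Lipschitz map
\[(t,x,w_1,\ldots,w_{d-1})\longmapsto\Big(t,\;x-\sum_{j=1}^{d-1}t^jw_j,\;w_1,\ldots,w_{d-1}\Big)\,.\]
Then $N_\delta(E')=O(|Z|N_\delta(E))$. By~\eqref{eq:horner}, $(t,L(t))\in E'$ whenever $(t,Q(t))\in E$. The linear case, with $dm$ in place of $m$, gives $N_\delta(E')\geq c'\delta^{\ve-1}\lambda^{dm+1}|Z||\cQ|$. Dividing by $|Z|$ completes the proof.
\end{proof}

\section{Random Parameters Are Optimal}\label{sec:main}

This section proves our main theorem.

\begin{thm}[Optimality of random parameters]\label{thm:main}
Let $P\in\cP(k,m,d)$ and $a,b\in\R^k$, and let $\Delta_r=kr-K_r(b|P)$. Then
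\begin{align}
K_r(b,P(b))&\geq kr+K_r(P(a)|a)-(dm+1)\Delta_r-o(r)\,,\label{eq:main1}\\
K_r(P(b))&\geq K_r(P(a))-(dm+1)\Delta_r-o(r)\,.\label{eq:main2}
\end{align}
In particular, if $\dim(b|P)=k$, then
\[\dim(P(b)|b)=\max_{a\in\R^k}\dim(P(a)|a)\qquad\text{and}\qquad\dim(P(b))=\max_{a\in\R^k}\dim(P(a))\,,\]
and likewise for $\Dim$. All of this holds relative to every oracle.
\end{thm}

Nothing is assumed about the competitor $a$, which may depend on both $P$ and $b$. The proof has two preliminary steps. The first compares a value of a one-variable polynomial with its top coefficient, that is, with its value at infinity.

\begin{lem}\label{lem:top}
Let $Q(\tau)=\sum_{j=0}^dc_j\tau^j$ with $c_j\in\R^m$ and $|c_j|\leq R$, let $|t|\leq R$, and let $w$ be a string. Then, relative to every oracle,
\[K_r(t,Q(t)|w)\geq r+K_r(c_d|w)-(dm+1)\big(r-K_r(t|Q,w)\big)-o(r)\,,\]
where the error term depends only on $m$, $d$, and $R$.
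\end{lem}

\begin{proof}
Let $\delta=2^{-r}$. A \emph{grid} point or polynomial is one whose coordinates lie in $\delta\Z$. Let $\alpha=K_r(t,Q(t)|w)$, and let $F$ be the set of grid points $p\in\R^{1+m}$ with $K(p|w)\leq\alpha$. Then $|F|\leq2^{\alpha+1}$, and $F$ can be enumerated from $w$, $r$, and $\alpha$.

For each grid polynomial $Q'$ with coefficients in $[-R-1,R+1]^m$, let $T(Q')$ be the set of grid points $t'\in[-R-1,R+1]$ such that $(t',Q'(t'))$ is within $C\delta$ of $F$. Here $C$ is an integer, depending only on $m,d,R$, large enough that $t\uh r\in T(Q\uh r)$. The set $T(Q\uh r)$ can be enumerated from $Q\uh r$, $w$, $r$, and $\alpha$. Hence $|T(Q\uh r)|\geq2^\sigma$ for some integer $\sigma\in[0,r]$ with
\[\sigma\geq K_r(t|Q,w)-O(\log r)\,.\]

Let $Y$ be the set of top coefficients of those $Q'$ with $|T(Q')|\geq2^\sigma$. This set contains $c_d\uh r$ and can be enumerated from $w$, $r$, $\alpha$, and $\sigma$, so
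\[\log|Y|\geq K_r(c_d|w)-O(\log r)\,.\]
Choose one such $Q'$ for each member of $Y$, and let $E$ consist of the points $(t',Q'(t'))$ with $t'\in T(Q')$. Then $N_\delta(E)=O(|F|)$. Lemma~\ref{lem:count} with $\lambda=2^{\sigma-r}$ gives
\[\alpha\geq(1-\ve)r-(dm+1)(r-\sigma)+\log|Y|-O_\ve(1)\]
for every $\ve>0$. The three displayed inequalities prove the lemma.
\end{proof}

The second step moves a given parameter to infinity along a line.

\begin{lem}\label{lem:two}
For $P\in\cP(k,m,d)$ and distinct $a,b\in\R^k$, relative to every oracle,
\[K_r(b,P(b)|a)\geq kr+K_r(P(a)|a)-(dm+1)\big(kr-K_r(b|P,a)\big)-o(r)\,.\]
\end{lem}

\begin{proof}
We omit $o(r)$ terms. Choose $i$ with $a_i\neq b_i$, and put $t=1/(b_i-a_i)$ and $\omega=t(b-a)$. Then $\omega_i=1$, and, given $a$, the points $b$ and $(\omega,t)$ determine each other by locally Lipschitz computable maps. Define
\[\Delta'=(k-1)r-K_r(\omega|P,a)\qquad\text{and}\qquad\Delta''=r-K_r(t|P,\omega,a)\,.\]
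Both are nonnegative, and their sum is $kr-K_r(b|P,a)$.

Let $Q(\tau)=\tau^dP(a+\omega/\tau)$. This is a polynomial of degree at most $d$ whose coefficients are polynomials in $(P,\omega,a)$. Its coefficient of $\tau^d$ is $P(a)$, and $Q(t)=t^dP(b)$. Lemma~\ref{lem:top} with $w=(\omega,a)\uh r$ gives
\begin{align*}
K_r(b,P(b)|a)&=K_r(\omega|a)+K_r(t,Q(t)|\omega,a)\\
&\geq K_r(\omega|a)+K_r(P(a)|\omega,a)+r-(dm+1)\Delta''\\
&=K_r(P(a)|a)+K_r(\omega|P(a),a)+r-(dm+1)\Delta''\\
&\geq K_r(P(a)|a)+kr-\Delta'-(dm+1)\Delta''\,.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We again omit $o(r)$ terms. Choose $c\in\R^k\setminus\{a,b\}$ generic for $(P,a,b)$. Lemma~\ref{lem:two} for the pair $(a,c)$ gives
\[K_r(P(c)|c)\geq K_r(c,P(c))-kr\geq K_r(P(a)|a)\,.\]
By~\eqref{eq:generic}, $K_r(b|P,c)=K_r(b|P)$, so Lemma~\ref{lem:two} for the pair $(c,b)$ gives
\[K_r(b,P(b))\geq kr+K_r(P(c)|c)-(dm+1)\Delta_r\,.\]
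Together these prove~\eqref{eq:main1}.

Now apply~\eqref{eq:main1} to the polynomial $P'(\theta)=P(\theta+c)$ and the parameters $a'=a-c$ and $b'=b-c$. Since $c$ and $a'$ are both generic for $(P,a,b)$, we have
\[K_r(P'(a')|a')=K_r(P(a))\qquad\text{and}\qquad K_r(b'|P')\geq K_r(b|P,c)=K_r(b|P)\,.\]
Also $K_r(b',P'(b'))\leq kr+K_r(P(b))$, and~\eqref{eq:main2} follows.

If $\dim(b|P)=k$, then $\Delta_r=o(r)$. The remaining assertions then follow from~\eqref{eq:main1}, \eqref{eq:main2}, and the bound $K_r(P(b)|b)\geq K_r(b,P(b))-kr$.
\end{proof}

\section{Projections without Transversality}\label{sec:proj}

A \emph{polynomial family} of degree $d$ is a family of maps $f_\theta:\R^n\to\R^m$, for $\theta\in\R^k$, of the form
\[f_\theta(x)=\sum_{|\beta|\leq d}\theta^\beta g_\beta(x)\,,\]
where $\beta$ ranges over multi-indices and the $g_\beta:\R^n\to\R^m$ are arbitrary Borel maps. In this section and the next, $\dim_*$ stands for either $\dim_H$ or $\dim_P$.

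\begin{thm}[Projection theorem for polynomial families]\label{thm:proj}
Let $(f_\theta)$ be a polynomial family of degree $d$, let $X\subseteq\R^n$ be nonempty and analytic, and let $h=\sup_{a\in\R^k}\dim_*f_a(X)$. Then $\dim_*f_\theta(X)=h$ for almost every $\theta$. Moreover, for $0<\gamma\leq h$,
\[\dim_H\big\{\theta\in\R^k:\dim_*f_\theta(X)\leq h-\gamma\big\}\leq k-\frac{\gamma}{dm}\,.\]
\end{thm}

Smooth dependence on $\theta$ would not suffice: consider $f_\theta(x)=\phi(\theta)x$ for a bump function $\phi$.

\begin{proof}
It suffices to prove the second assertion, because sets of dimension less than $k$ are null. Let $Z$ be the exceptional set in that assertion. Let $\cE\subseteq\cP(k,m,d)$ be the analytic set of polynomials $\theta\mapsto f_\theta(x)$, for $x\in X$.

Fix $\alpha\in(0,h)$ and a parameter $a$ with $\dim_*f_a(X)>\alpha$. The set $f_a(X)$ is analytic, so it carries a compactly supported probability measure $\nu$ such that, for $\nu$-almost every $y$, the sequence $-r^{-1}\log\nu(I_r(y))$ has lower limit at least $\alpha$ in the Hausdorff case and upper limit at least $\alpha$ in the packing case. In the first case this is Frostman's lemma. In the second it follows from the theorem of Joyce and Preiss~\cite{JoyPre95} and the density theorem for packing measure~\cite{Matt95}. By the Jankov--von Neumann selection theorem~\cite{Kech95}, $\nu$ is the image under $P\mapsto P(a)$ of a probability measure $\mu$ concentrated on $\cE$. Let $A$ be an oracle that computes $a$ and satisfies part~2 of Observation~\ref{obs:typ} for $\mu$.

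Let $b\in Z$. By Theorem~\ref{thm:p2s} there is an oracle $B$, which we may take to compute $A$ and $b$, that attains the minimum for $\dim_*f_b(X)$. By Observation~\ref{obs:typ} there is a polynomial $P\in\cE$ such that
\begin{equation}\label{eq:indep}
K_r^B(P)\geq K^A_r(P)-O(\log r)\,,
\end{equation}
and such that $\dim^A(P(a))\geq\alpha$ in the Hausdorff case and $\Dim^A(P(a))\geq\alpha$ in the packing case.

We omit $o(r)$ terms from here on. Since $K^B_r(P)\leq K_r^A(P|b)\leq K_r^A(P)$, inequality~\eqref{eq:indep} shows that these three quantities agree. By the chain rule, $K^A_r(b|P)=K^A_r(b)$. Therefore
\begin{align*}
K_r^B(P(b))&=K_r^B(P)-K^B_r(P|P(b))\\
&\geq K^A_r(P|b)-K_r^A(P|P(b),b)\\
&=K_r^A(b,P(b))-K_r^A(b)\\
&\geq K_r^A(P(a))-dm\big(kr-K_r^A(b)\big)\,,
\end{align*}
where the last step is~\eqref{eq:main1} relative to $A$. Divide by $r$, and take lower limits in the Hausdorff case and upper limits in the packing case. Since $P(b)\in f_b(X)$, we obtain
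\[h-\gamma\geq\alpha-dm\big(k-\dim^A(b)\big)\,.\]
The oracle $A$ does not depend on $b$, so Theorem~\ref{thm:p2s} gives $\dim_H(Z)\leq k-(\alpha-h+\gamma)/(dm)$. Now let $\alpha$ tend to $h$.
\end{proof}

For linear maps, the competitor need not belong to the family. Let $\pi_W$ denote orthogonal projection onto a subspace $W$.

\begin{thm}\label{thm:limit}
Let $M(\theta)$ be an $m\times n$ matrix of polynomials in $\theta\in\R^k$ that has rank $m$ somewhere. Where the rank is $m$, let $W_\theta$ be the row space of $M(\theta)$. Let $\mathcal W$ be the closure of the set of these subspaces in the Grassmannian. For every nonempty analytic $X\subseteq\R^n$ and almost every $\theta$,
\[\dim_*\pi_{W_\theta}(X)=\max_{W\in\mathcal W}\dim_*\pi_W(X)\,.\]
\end{thm}

\begin{proof}
The rank is $m$ almost everywhere, and there $\dim_*\pi_{W_\theta}(X)=\dim_*M(\theta)X$. By Theorem~\ref{thm:proj}, this equals a constant $h$ almost everywhere. Given $W\in\mathcal W$, we must show that $\dim_*\pi_W(X)\leq h$.

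By semialgebraic curve selection~\cite{BoCoRo98}, there is a semialgebraic curve $\theta(u)$, possibly unbounded, with $W_{\theta(u)}\to W$ as $u\to0^+$. After replacing $u$ by a power of $u$, we may assume that $\theta(u)$ is a convergent Laurent series with at most a pole at $0$. Choose an $m\times m$ submatrix of $M(\theta(u))$ whose determinant has the least order at $0$, and let $H(u)$ be its inverse. By Cramer's rule, $H(u)M(\theta(u))$ has no pole at $0$. It contains an identity submatrix, so its value $M_0$ at $0$ has rank $m$ and row space $W$.

Let $\hat H$ and $\hat\theta$ be the Laurent polynomials obtained from $H$ and $\theta$ by deleting all terms of order at least $L$. For $\eta\in\R^k$, put
\[\tilde M(u,\eta)=\hat H(u)\,M\big(\hat\theta(u)+u^L\eta\big)\,.\]
If $L$ is large, then $\tilde M(u,\eta)-H(u)M(\theta(u))$ involves only positive powers of $u$. Thus $\tilde M$ is a polynomial in $(u,\eta)$, and $\tilde M(0,\eta)=M_0$. In particular, $\hat H(u)$ is invertible for all but finitely many $u$.

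By Theorem~\ref{thm:proj}, $\dim_*\tilde M(u,\eta)X\geq\dim_*\pi_W(X)$ for almost every $(u,\eta)$. For each $u\neq0$ with $\hat H(u)$ invertible, the left-hand side equals $h$ for almost every $\eta$. Fubini's theorem completes the proof.
\end{proof}

Here is an example. Gan, Guo, and Wang~\cite{GaGuWa24} proved the following. Let $\phi$ be a smooth curve in $\R^n$ such that $\phi,\phi',\ldots,\phi^{(n-1)}$ are everywhere linearly independent. For every Borel set $X$ and almost every $\tau$, the projection of $X$ onto the span of $\phi(\tau),\ldots,\phi^{(m-1)}(\tau)$ has Hausdorff dimension $\min\{m,\dim_H(X)\}$. For representations of $\mathrm{SL}_2(\R)$, this handles one special subspace of each dimension. Theorem~\ref{thm:limit} extends it to all subspaces.

\begin{cor}
Let $\rho$ be an irreducible representation of $\mathrm{SL}_2(\R)$ on $\R^n$, and let $\pi:\R^n\to\R^m$ be any linear surjection. For every Borel set $X\subseteq\R^n$ and Haar-almost every $g$,
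\[\dim_H\pi(\rho(g)X)=\min\{m,\dim_H(X)\}\,.\]
\end{cor}

\begin{proof}
Let $u^+(\tau)$ and $u^-(\tau)$ be the upper and lower unipotent one-parameter subgroups. The map $g(\theta)=u^+(\theta_1)u^-(\theta_2)u^+(\theta_3)$ is a diffeomorphism from $\{\theta_2\neq0\}$ onto a dense open set of full measure. Apply Theorem~\ref{thm:limit} to $M(\theta)=\pi\rho(g(\theta))$. The set $\mathcal W$ is then the closure of the orbit of the row space $W$ of $\pi$, so it is invariant under the group.

Write $\rho(u^\pm(\tau))=\exp(\tau J_\pm)$, where each $J_\pm$ is nilpotent with a single Jordan block. The subspace $W\exp(\tau J_+)$ has polynomial Pl\"ucker coordinates, so it has a limit $W_\infty\in\mathcal W$ as $\tau\to\infty$. This limit is invariant under $J_+$. The only such subspace of dimension $m$ is the span of $e,eJ_-,\ldots,eJ_-^{m-1}$, where $e$ is a nonzero row vector with $eJ_+=0$. Hence $\mathcal W$ contains every $W_\infty\exp(\tau J_-)$, and these are the subspaces of~\cite{GaGuWa24} for $\phi(\tau)=e\exp(\tau J_-)$. So the maximum in Theorem~\ref{thm:limit} is $\min\{m,\dim_H(X)\}$.
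\end{proof}

\section{Unions of Rational Varieties}\label{sec:ext}

A \emph{rational map} from $\R^k$ to $\R^n$ is a quotient $f=P/q$, where $P$ is a polynomial map and $q$ is a nonzero real-valued polynomial. Its domain is $D_f=\{q\neq0\}$.

\begin{thm}[Extension theorem]\label{thm:ext}
Let $\mathcal F$ be any nonempty set of rational maps from $\R^k$ to $\R^n$. For each $f\in\mathcal F$, let $T_f\subseteq D_f$ have Hausdorff dimension $k$. Then
\[\dim_*\bigcup_{f\in\mathcal F}f(T_f)=\dim_*\bigcup_{f\in\mathcal F}f(D_f)\,.\]
\end{thm}

Neither measurability nor a bound on the degrees is required. Affine maps give the theorem for $k$-planes, and stereographic charts give it for $k$-spheres.

\begin{proof}
Let $A$ attain the minimum in Theorem~\ref{thm:p2s} for the smaller union, and work relative to $A$. Fix $f=P/q\in\mathcal F$, $a\in D_f$, and $\ve>0$. Define the polynomial map
\[S(\theta,\sigma)=\big(\sigma q(\theta),\,\sigma P(\theta)\big)\]
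on $\R^{k+1}$. By Theorem~\ref{thm:p2s} there is a point $b\in T_f$ with $\dim(b|S)\geq k-\ve$. Choose $\sigma\neq0$ generic for $(S,a,b)$. Then $\dim(b,\sigma|S)\geq k+1-\ve$.

For $\theta\in\{a,b\}$, the points $S(\theta,\sigma)$ and $(\sigma q(\theta),f(\theta))$ determine each other, and $\sigma q(\theta)$ is generic for $f(\theta)$. Hence
\[K_r(S(\theta,\sigma))=K_r(f(\theta))+r+o(r)\,.\]
Inequality~\eqref{eq:main2} for $S$ now gives $K_r(f(a))\leq K_r(f(b))+C\ve r+o(r)$, where $C$ depends only on $f$. The point $f(b)$ lies in the smaller union, and $\ve$ is arbitrary. So $\dim^A(f(a))$ in the Hausdorff case, or $\Dim^A(f(a))$ in the packing case, is at most the dimension of that union. This holds for all $f$ and $a$, so Theorem~\ref{thm:p2s} completes the proof.
\end{proof}

\section{Furstenberg Sets in Euclidean Spaces}\label{sec:furst}

We now consider parameters that are random only up to some precision. Throughout this section, $n\geq2$ and $0<s\leq1$. A line in $\R^n$ is written $\{(t,u+tv):t\in\R\}$ with $u,v\in\R^{n-1}$, and
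\[D=\frac{n-1}{2}+\frac{n+1}{2}\,s\,.\]

Call $T\subseteq\R$ \emph{$s$-spaced} if there are a constant $c>0$ and positive integers $r_i$ with $r_{i+1}/r_i\to\infty$ such that $T=\bigcap_iT_i$ for a decreasing sequence of sets $T_i$ of the following kind.
\begin{enumerate}
\item $T_i$ is a nonempty finite union of closed intervals of length $2^{-r_i}$ whose left endpoints are $2^{-sr_i}$-separated.
\item Each interval of $T_i$ contains at least $c\,2^{sr_{i+1}-r_i}$ intervals of $T_{i+1}$.
\end{enumerate}
This is the kind of Cantor set that underlies Wolff's examples~\cite{Wolf99}.

\begin{thm}\label{thm:furst}
\mbox{}
\begin{enumerate}
\item Fix $R\geq1$. Suppose that there are at least $\delta^{1-n}/R$ lines with $|u|,|v|\leq R$ and $(\delta/R)$-separated slopes. Suppose that a bounded set $E$ contains, on each line, at least $\delta^{-s}/R$ points whose first coordinates lie in $[-R,R]$ and are $(\delta^s/R)$-separated. Then $N_\delta(E)\geq\delta^{-D+o(1)}$ as $\delta\to0$.
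\item Let $s\leq\frac2{n+1}$ and $E\subseteq\R^n$. Suppose that for every $v$ in a set of positive measure there are a point $u$ and an $s$-spaced set $T$ with $(t,u+tv)\in E$ for all $t\in T$. Then $\dim_H(E)\geq D$.
\end{enumerate}
\end{thm}

Wolff's lattice example, taken in each coordinate, shows that part~1 is sharp for all $n$ and $s$. Let $L=\lceil\delta^{-1/2}\rceil$ and $H=\lceil\delta^{-s/2}\rceil$. Use the lines $t\mapsto((1-t)y+t\sqrt2z)/L$ with $y,z\in\{1,\ldots,L\}^{n-1}$, and the values $t=p/(p+\sqrt2q)$ with $p,q\in[H,2H]$ coprime. The hypotheses hold for a suitable $R$. At each of these values of $t$, the lines take only the $O((HL)^{n-1})$ values $(1-t)(qy+pz)/(qL)$.

Both parts follow from a bound for a single point on a line. It interpolates between half the complexity of the slope, which is the classical two-point bound, and its full complexity, which is Lemma~\ref{lem:top}.

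\begin{lem}\label{lem:furst}
Fix $R\geq1$ and $0<\ve<1/3$, and let $r$ be sufficiently large in terms of $n$, $R$, and $\ve$. Let $|u|,|v|,|t|\leq R$ and $\ell=(u,v)\uh r$. Relative to any oracle, if $3\ve r\leq j\leq r$ and $K(t\uh j\,|\,\ell)\geq j-\ve r$, then
\[K_r(t,u+tv)\geq K_r(t|u,v)+\frac{K_r(v)+K_j(v)}{2}-O(\ve r)\,,\]
where the implied constant depends only on $n$.
\end{lem}

\begin{proof}
Put
\[i=j-\lceil2\ve r\rceil\,,\quad p=(t,u+tv)\uh r\,,\quad q=p\uh i\,,\quad v_0=v\uh(r-j)\,,\quad\sigma=K(t\uh r\,|\,\ell)\,.\]
We find a second point on the line that shares the information $q$ with $p$ and is far enough from $p$ to determine $v_0$. This is a pointwise form of counting pairs of points inside cells, as in proofs of the Szemer\'edi--Trotter theorem.

The following three claims are proved in the appendix. The first applies Lemma~\ref{lem:top} to the leading digits of the slope, the second applies it to the trailing digits, and the third supplies the second point.

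\begin{cla}\label{cla:coarse}
$K(q)\geq i+K_j(v)-O(\ve r)$.
\end{cla}
\begin{cla}\label{cla:fine}
$K(p,v_0)\geq K_r(v)+\sigma-O(\ve r)$.
\end{cla}
\begin{cla}\label{cla:second}
There is a point $p'$, described by $O(r)$ bits, such that
\[K(p'|q)\leq K(p|q)\,,\quad K(v_0|p,p')=O(\log r)\,,\quad K(p'|p,v_0)\geq\sigma-i-O(\log r)\,.\]
\end{cla}

Since $q$ is a truncation of $p$, the claims give, up to $O(\ve r)$,
\begin{align*}
2K(p)&=2K(q)+2K(p|q)\\
&\geq K(q)+K(p,p')\\
&=K(q)+K(p,v_0)+K(p'|p,v_0)\\
&\geq K_j(v)+K_r(v)+2\sigma\,.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:furst}]
For part~1, let $r=\lceil\log(1/\delta)\rceil$ and $j=\lfloor sr\rfloor$. Work relative to an oracle that lists the dyadic cubes of side $2^{-r}$ that meet $E$. By counting, one of the lines has $K_r(v)\geq(n-1)r-O(1)$, and hence $K_j(v)\geq(n-1)j-O(\log r)$. Again by counting, one of the given points on this line has $K(t\uh j\,|\,\ell)\geq j-O(1)$. Lemma~\ref{lem:furst} applies for every small $\ve$, so
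\[\log N_\delta(E)\geq K_r(t,u+tv)-O(\log r)\geq j+\frac{(n-1)(r+j)}2-o(r)=Dr-o(r)\,.\]

For part~2, work relative to an oracle $A$ that attains the minimum for $\dim_H(E)$ in Theorem~\ref{thm:p2s}. Choose one of the given slopes $v$ with $\dim(v)=n-1$, and let $u$, $T$, and $(r_i)$ be associated with it.

Let $\nu$ be the probability measure on $T$ that divides the mass of each interval of $T_i$ equally among the intervals of $T_{i+1}$ inside it. Each interval of $T_i$ has mass at most $c^{-1}2^{r_{i-1}-sr_i}=2^{-sr_i+o(r_i)}$. Suppose that $sr_i\leq r<sr_{i+1}$. An interval of length $2^{-r}$ meets $O(1)$ intervals of $T_i$ and $O(2^{sr_{i+1}-r})$ intervals of $T_{i+1}$, so its mass is at most $2^{-sr_i-(r-r_i)_++o(r)}$, where $x_+=\max\{x,0\}$. By Observation~\ref{obs:typ}, some $t\in T$ satisfies
\begin{equation}\label{eq:profile}
K_r^{u,v}(t)\geq sr_i+(r-r_i)_+-o(r)\qquad\text{whenever }sr_i\leq r<sr_{i+1}\,.
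\end{equation}

If $r\geq2r_i$, then Lemma~\ref{lem:top} and~\eqref{eq:profile} give, up to $o(r)$,
\[K_r(t,u+tv)\geq n\big(r-(1-s)r_i\big)\geq\frac{n(1+s)}{2}\,r\geq Dr\,.\]
If $r<2r_i$, then $j=\lceil sr_i\rceil$ lies in $[sr/2,r]$, and~\eqref{eq:profile} at precision $j$ gives $K(t\uh j\,|\,\ell)\geq j-o(r)$. Lemma~\ref{lem:furst} then gives, up to $o(r)$,
\[K_r(t,u+tv)\geq\frac{n-1}2\,r+\frac{n+1}{2}\,sr_i+(r-r_i)_+\geq Dr\,,\]
because $\frac{n+1}2s\leq1$. Thus $E$ contains a point of dimension at least $D$ relative to $A$, and $\dim_H(E)\geq D$.
\end{proof}

\section{Conclusion}

Kolmogorov complexity, and with it fractal dimension, can only drop when a parameter of a polynomial family is specialized. Three questions remain open here. Does the same hold for algebraic or real-analytic families that have no rational parametrization? Can the spacing hypothesis be removed from part~2 of Theorem~\ref{thm:furst}? Finally, can a long enough fixed list of rational parameters replace the random one, up to a small loss? The last question is a form of the arithmetic Kakeya conjecture of Katz and Tao~\cite{KatTao02}.

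\appendix
\section{Appendix}

\subsection{Proof of Observation~\ref{obs:typ}}

By Kraft's inequality, the cubes $I_r(x)$ with $\mu(I_r(x))<r^{-2}2^{-K^A_r(x)}$ have total measure at most $r^{-2}$. Part~1 follows from the Borel--Cantelli lemma. It implies that $-\log\mu(I_r(x))=O(r)$ for almost every $x$.

For part~2, let $A$ list, for each $r$, the cubes of side $2^{-r}$ and positive measure in order of nonincreasing measure. The position of $I_r(x)$ in this list is at most $1/\mu(I_r(x))$. This position and $r$ determine $x\uh r$.\qed

\subsection{The linear case of Lemma~\ref{lem:count}}

Let $n=m+1$. Implied constants may depend on $m$, $R$, and $\ve$. Let $f$ be the indicator function of the $3\delta$-neighborhood of $E$, so that $\|f\|_n^n=O(\delta^nN_\delta(E))$.

Fix $Q\in\cQ$. The given points $(t,Q(t))$ lie on a segment of bounded length, so some unit segment of this line contains $\Omega(\lambda/\delta)$ of them. Let $e$ be within $\delta$ of the direction of the line, and consider the tube of direction $e$ centered at the midpoint of this unit segment. Each of these points is within $\delta$ of a point on the axis of the tube. The balls of radius $\delta$ about the axis points have bounded overlap, and $f=1$ on them. Hence $f^*_\delta(e)=\Omega(\lambda)$.

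The directions of the lines are $\Omega(\delta)$-separated, so these vectors $e$ fill a set of measure $\Omega(\delta^m|\cQ|)$. Theorem~\ref{thm:kakeya}, with $\ve/n$ in place of $\ve$, gives
\[\lambda^n\delta^m|\cQ|=O\big(\delta^{n-\ve}N_\delta(E)\big)\,,\]
which is the required bound.\qed

\subsection{Claims in the proof of Lemma~\ref{lem:furst}}

Let $\tau=t\uh r$ and $\beta=K(\tau\,|\,\ell,t\uh j)$. The chain rule and the hypothesis of the lemma give
\begin{equation}\label{eq:beta}
j-\ve r-O(\log r)\leq\sigma-\beta\leq j+O(\log r)\,.
\end{equation}

\begin{proof}[Proof of Claim~\ref{cla:coarse}]
The hypothesis implies that $K(t\uh i\,|\,\ell)\geq i-\ve r-O(\log r)$. Lemma~\ref{lem:top} at precision $i$, applied to the affine map with coefficients $u$ and $v$, gives $K(q)\geq i+K_i(v)-O(\ve r)$. Finally, $K_i(v)\geq K_j(v)-O(\ve r)$, because $j-i=O(\ve r)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cla:fine}]
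Let $v'=2^{r-j}(v-v_0)$, and let $u'$ be the fractional part of $2^{r-j}u$. Both lie in $[0,1)^{n-1}$. Put $p^*=(t,u'+tv')\uh j$. The point $u'+tv'$ is bounded, and
\[u'+tv'\equiv2^{r-j}\big((u+tv)-tv_0\big)\pmod{\Z^{n-1}}\,,\]
so $K(p^*|p,v_0)=O(\log r)$. The string $\ell$ determines $v_0$ and $(u',v')\uh j$, so also $K(p^*,v_0\,|\,\ell,t\uh j)=O(\log r)$. Consequently,
\[K(p,v_0)\geq K(v_0)+K(p^*|v_0)+\beta-O(\log r)\,.\]
Lemma~\ref{lem:top} at precision $j$, with $w=v_0$ and coefficients $u'$ and $v'$, gives
\[K(p^*|v_0)\geq j+K(v'\uh j\,|\,v_0)-O(\ve r)\,.\]
Since $v_0$ and $v'\uh j$ together determine $v\uh r$, the claim follows from~\eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cla:second}]
Let $S$ be the set of $\tau'\in2^{-r}\Z\cap[-R-1,R+1]$ that satisfy the following two conditions.
\begin{enumerate}
\item $K(\tau'\,|\,\ell,\tau'\uh j)\leq\beta$.
\item There is a point $p'=(\tau',x')\in2^{-r}\Z^n$ such that $K(p'|q)\leq K(p|q)$ and $x'$ is within $C2^{-r}$ of $u\uh r+\tau'(v\uh r)$.
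\end{enumerate}
For a suitable integer $C$, depending only on $n$ and $R$, we have $\tau\in S$. The set $S$ can be enumerated from $\ell$, $t\uh i$, and $O(\log r)$ further bits, because these determine $q$. Hence
\[\log|S|\geq\sigma-i-O(\log r)\,.\]

The members of $S$ within $2^{-j}$ of $\tau$ have at most three truncations at precision $j$, so the first condition bounds their number by $3\cdot2^{\beta+1}$. By~\eqref{eq:beta} and the choice of $i$, we have $\beta\leq\sigma-i-\ve r+O(\log r)$. For large $r$, therefore, at least half of the members of $S$ are farther than $2^{-j}$ from $\tau$. By counting, one of these satisfies
\[K(\tau'\,|\,\ell,\tau)\geq\sigma-i-O(\log r)\,.\]

Let $p'$ be a point that the second condition provides for this $\tau'$. Then $K(p'|q)\leq K(p|q)$. The slope of the line through $p$ and $p'$ is within $O(2^{j-r})$ of $v$, so $K(v_0|p,p')=O(\log r)$. Finally, $K(p,v_0\,|\,\ell,\tau)=O(\log r)$, so
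\[K(p'|p,v_0)\geq K(\tau'\,|\,\ell,\tau)-O(\log r)\geq\sigma-i-O(\log r)\,.\qedhere\]
\end{proof}

\end{document}
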